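# Determining Gauss curvature from local boundary measurements in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet-to-Neumann map of the prescribed Gauss curvature equation, known near a single boundary value, determines the curvature on every smooth bounded domain in $\mathbb R^n$, $n\ge2$. We assume nothing about the convexity or topology of the domain, or about the boundary values of the curvature. In the plane, any boundary arc suffices. For $n\ge3$, measurements on part of the boundary determine the curvature outside the convex hull of the remaining part. The proof for $n\ge 3$ uses no Calderón-type uniqueness theorem. It continues the data analytically to solutions close to a Pogorelov singularity, and these solutions measure line integrals of the curvature.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded connected open set with smooth boundary and outer normal $\nu$. Let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. Call $u\in C^2(\overline\Omega)$ *admissible* if $D^2u>0$ on $\overline\Omega$. For a known smooth positive function $F$ on $\mathbb R^n$, consider
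$$
\mathcal K[u]:=\frac{\det D^2u}{F(\nabla u)}=K\quad\text{in }\Omega,\qquad u=\varphi\quad\text{on }\partial\Omega. \tag{1}
$$
The Gauss curvature equation is the case $F(p)=(1+|p|^2)^{(n+2)/2}$, and the Monge–Ampère equation is the case $F=1$. Both satisfy

**(F)** $F$ is real analytic and $F^{1/n}$ is convex.

An admissible solution of (1) is unique, and smooth admissible solvability is an open condition on $\varphi$ (Section 2). When the solution exists, put $\Lambda_K(\varphi)=\partial_\nu u|_{\partial\Omega}$.

Throughout, $K_1,K_2\in C^\infty(\overline\Omega)$ are positive, and $\varphi_0$ is a boundary value for which the two problems have admissible solutions $u_1,u_2\in C^\infty(\overline\Omega)$. We use two hypotheses, of which the first implies the second.

**(H)** $\Lambda_{K_1}(\varphi_0+h)=\Lambda_{K_2}(\varphi_0+h)$ on $\Gamma$, for all $h\in C_c^\infty(\Gamma)$ in some neighbourhood of $0$ in $C^\infty(\partial\Omega)$.

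**(H₁)** $\Lambda_{K_1}(\varphi_0)=\Lambda_{K_2}(\varphi_0)$ and $D\Lambda_{K_1}(\varphi_0)h=D\Lambda_{K_2}(\varphi_0)h$ on $\Gamma$, for all $h\in C_c^\infty(\Gamma)$.

### Previous results

For Gauss curvature, the best result I know is due to Lin [L]. It gives $K_1=K_2$ under (H) when $n=2$, $\Omega$ is simply connected, $\Gamma=\partial\Omega$, and the first boundary jets of $K_1$ and $K_2$ agree. Lin notes that the proof needs only (H₁) and $K_1=K_2$ on $\partial\Omega$.

For $F=1$, planar uniqueness from data near one solution is due to Liimatainen and Lin [LL] and to Uhlmann and Zimmermann [UZ1]. The latter also treat $n\ge3$ when the coefficients and domain are real analytic, and leave the smooth case open.

Also for $F=1$, Cârstea and Ghosh [CG] prove uniqueness on convex domains in all dimensions, using arbitrarily large boundary values. Uhlmann and Zimmermann [UZ2] extend this to $L^1$ sources. That scaling is not available for Gauss curvature: under $u\mapsto\lambda u$, the factor $F(\nabla u)$ grows like $\lambda^{n+2}$ and the determinant only like $\lambda^n$.

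Finally, a recent preprint [O] announces a solution of the smooth anisotropic Calderón problem for $n\ge3$, up to a diffeomorphism. None of the three theorems below depends on it.

### New results

**Theorem 1.** *Let $n\ge3$, and assume (F) and (H).*

*(a) If $\Gamma=\partial\Omega$, then $K_1=K_2$ in $\Omega$.*

*(b) For any $\Gamma$, we have $K_1=K_2$ in $\Omega\setminus\operatorname{conv}(\partial\Omega\setminus\Gamma)$.*

*(c) If $\Gamma$ meets every component of $\partial\Omega$, and $K_1=K_2$ in a neighbourhood of $\partial\Omega\setminus\Gamma$, then $K_1=K_2$ in $\Omega$.*

Part (b) gives global uniqueness when the inaccessible boundary lies in a hyperplane or bounds a convex cavity. Theorem 1 is new also for $F=1$, since it needs neither large data, nor a convex domain, nor analytic $K_j$.

**Theorem 2.** *Let $n=2$, with $\Omega$, $\Gamma$ and the smooth positive function $F$ arbitrary. Then (H₁) implies $K_1=K_2$ in $\Omega$.*

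Theorem 2 removes the full-data, topological and boundary assumptions of [L]. It follows from a theorem of Imanuvilov, Uhlmann and Yamamoto together with the next result, which extends Lin's gauge rigidity to all dimensions and to partial data. Put $\Sigma_j=\operatorname{Cof}(D^2u_j)/F(\nabla u_j)$.

**Theorem 3.** *Let $n\ge2$, let $F$ be smooth and positive, and assume (H₁). Suppose that a $C^2$ diffeomorphism $J$ of $\overline\Omega$ fixes $\Gamma$ pointwise and satisfies*
$$
\Sigma_2\circ J=|\det DJ|^{-1}\,DJ\,\Sigma_1\,DJ^T. \tag{2}
$$
*Then $J=\mathrm{id}$ and $K_1=K_2$.*

For $n\ge3$, I obtain global uniqueness from an arbitrary patch, with no prior information on $K$, only conditionally on [O]. See the remark at the end of Section 7.

### Method

We first show that boundary data determine the nonlinear response to small sources in the region where $K_1=K_2$ is already known. This lets us cut a cavity there. Convexity of the class of subsolutions and analytic continuation then allow large changes of the data on the cavity wall.

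We choose these data so that the solution is almost constant along a short chord through the unknown region. This is possible for $n\ge3$ because of Caffarelli's Lipschitz variant [C] of Pogorelov's singular solution. In a thin tube around the chord, the equation reduces to a linear ODE. The use of a cylindrical profile and an ODE on chords comes from [CG]. Here the profile has bounded gradient and lives in a shrinking tube.

## 2. Preliminaries

The facts (P1)–(P4) below will be used on $\Omega$ and on auxiliary domains.

For admissible $u,v$, put $u_s=v+s(u-v)$. Then
$$
\log\mathcal K[u]-\log\mathcal K[v]
=\Big(\int_0^1(D^2u_s)^{-1}ds\Big):D^2(u-v)-\Big(\int_0^1(\nabla\log F)(\nabla u_s)\,ds\Big)\cdot\nabla(u-v).
$$
The right side is a uniformly elliptic operator without zeroth-order term, applied to $u-v$. The maximum principle and classical unique continuation give the following two facts.

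**(P1) Comparison.** Let $u,v$ be admissible on the closure of a bounded open set $G$. If $\mathcal K[u]\ge\mathcal K[v]$ in $G$ and $u\le v$ on $\partial G$, then $u\le v$ in $G$.

**(P2) Unique continuation.** Let $u,v$ be smooth and admissible, with $\mathcal K[u]=\mathcal K[v]$ in a connected open set. If they have the same Cauchy data on a smooth open piece of its boundary, they agree in that set.

Since $\operatorname{Cof}D^2u$ is divergence free and $(\operatorname{Cof}D^2u)D^2u=(\det D^2u)I$, the linearization of $\mathcal K$ at $u_j$ is
$$
L_jv=\Sigma_j:D^2v-K_j(\nabla\log F)(\nabla u_j)\cdot\nabla v=\operatorname{div}(\Sigma_j\nabla v). \tag{3}
$$
Write $v_{j,h}$ for the solution of $L_jv=0$ with boundary value $h$.

**(P3) The solution map.** Fix $\alpha\in(0,1)$, and put $Y=C^\alpha(\overline\Omega)\times C^{2,\alpha}(\partial\Omega)$. Consider the smooth map $u\mapsto(\mathcal K[u],u|_{\partial\Omega})$ on admissible functions in $C^{2,\alpha}(\overline\Omega)$. It is injective by (P1), and its derivative is invertible by Schauder theory [GT]. So it is a diffeomorphism onto an open subset of $Y$. Smooth data have smooth solutions, by elliptic regularity.

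Under (F), this map is real analytic, because $1/F$ extends holomorphically near every compact subset of $\mathbb R^n$. Its inverse is then real analytic too.

For small $(f,h)\in Y$, let $S_j(f,h)$ be the solution of
$$
\mathcal K[u]=K_j+f,\qquad u|_{\partial\Omega}=\varphi_0+h .
$$
Under (F), analyticity along rays extends (H) to all $h\in C_c^\infty(\Gamma)$ of small $C^{2,\alpha}$ norm.

**(P4) Subsolutions.** Assume (F). A *subsolution* for $K$ is a smooth admissible function with
$$
(\det D^2u)^{1/n}\ge K^{1/n}F(\nabla u)^{1/n}.
$$
The left side is concave in $D^2u$ and the right side is convex in $\nabla u$. Hence convex combinations of subsolutions are subsolutions.

For $\eta>0$, choose a smooth convex function $\mu$ with $\mu(s)=|s|$ for $|s|\ge\eta$, and set
$$
\max\nolimits_\eta(a,b)=\tfrac12\big(a+b+\mu(a-b)\big).
$$
This is at least $\max(a,b)$, with equality when $|a-b|\ge\eta$. If $u,v$ are subsolutions, so is $w=\max_\eta(u,v)$. Indeed, with $\theta=\frac12(1+\mu'(u-v))\in[0,1]$,
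$$
\nabla w=\theta\nabla u+(1-\theta)\nabla v,\qquad D^2w\ge\theta D^2u+(1-\theta)D^2v.
$$

We use the following case of **Guan's theorem** [G]. *On any smooth bounded domain, not necessarily convex, let $K$ be smooth and positive up to the boundary, and assume (F). If $\varphi$ is the trace of a subsolution on the closed domain, then (1) has an admissible solution that is smooth up to the boundary.*

## 3. The measured boundary

For a positive definite matrix $H$ and a unit vector $\nu$, expansion of minors gives
$$
\operatorname{Cof}(H+c\,\nu\otimes\nu)=\operatorname{Cof}H+c\,\Theta,\qquad \Theta=\operatorname{Cof}(H|_{\nu^\perp})\oplus0. \tag{4}
$$
Here $\Theta\nu=0$, and $\Theta$ is positive definite on $\nu^\perp$.

**Lemma 4.** *Assume (H₁). For $h\in C_c^\infty(\Gamma)$, we have on $\Gamma$*
$$
\nabla u_1=\nabla u_2,\qquad \nabla v_{1,h}=\nabla v_{2,h},\qquad \Sigma_1\nabla v_{1,h}\cdot\nu=\Sigma_2\nabla v_{2,h}\cdot\nu. \tag{5}
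$$
*Moreover, $u_1-u_2$ vanishes to infinite order on $\Gamma$.*

*Proof.* The first two identities are immediate from (H₁). Differentiating the first tangentially shows that $D^2u_2-D^2u_1$ is a multiple of $\nu\otimes\nu$ on $\Gamma$. By (4), $\Sigma_1\nu=\Sigma_2\nu$ there, which gives the third identity. Green's formula now yields, also for complex $h\in C_c^\infty(\Gamma)$,
$$
\int_\Omega(\Sigma_2-\Sigma_1)\nabla v_{1,h}\cdot\overline{\nabla v_{2,h}}\,dx=0. \tag{6}
$$

For the last assertion we use oscillating data, as in Kohn and Vogelius [KV]. Take boundary normal coordinates $(x',s)$ near a point of $\Gamma$, where $s$ is the distance to the boundary. Suppose that for some $k\ge0$ the Taylor expansion in $s$ begins
$$
u_2-u_1=\frac{c(x')s^{k+2}}{(k+1)(k+2)}+O(s^{k+3}).
$$
This holds for $k=0$, so by induction it suffices to prove $c=0$. By (4),
$$
\Sigma_2-\Sigma_1=s^kc(x')\Theta_0(x')+O(s^{k+1}), \tag{7}
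$$
where $\Theta_0\nu=0$ and $\Theta_0$ is positive definite on $\nu^\perp$.

Fix $\xi\in\mathbb R^{n-1}\setminus\{0\}$ and a real cutoff $\chi(x')$. Take $h=\chi e^{i\lambda x'\cdot\xi}$ with $\lambda\to\infty$. In the variable $\tau=\lambda s$, Taylor expansion of the coefficients gives
$$
\lambda^{-2}e^{-i\lambda x'\cdot\xi}L_je^{i\lambda x'\cdot\xi}\sim q_j(x',-\partial_\tau)+\sum_{l\ge1}\lambda^{-l}R_{jl}.
$$
The $R_{jl}$ are differential operators in $(x',\tau)$ with coefficients polynomial in $\tau$. By ellipticity, the quadratic polynomial $q_j(x',\cdot)$ has exactly one root $\mu_j(x')$ with positive real part. This root is simple and smooth in $x'$.

Consider the class of functions $p(x',\tau)e^{-\mu_j\tau}$, with $p$ polynomial in $\tau$ and supported over $\operatorname{supp}\chi$. The $R_{jl}$ preserve this class, and $q_j(x',-\partial_\tau)w=g$ is solvable in it with $w|_{\tau=0}=0$. Solving successively, we obtain
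$$
\tilde v_j=\eta(s)\,e^{\lambda(ix'\cdot\xi-\mu_js)}\Big(\chi+\sum_{l=1}^{k+2}\lambda^{-l}p_{jl}(x',\lambda s)\Big),
$$
where $\eta$ is a cutoff equal to $1$ near $0$. This function has trace $h$, and $L_j\tilde v_j=O(\lambda^{-k-1})$ uniformly. Thus $\|v_{j,h}-\tilde v_j\|_{H^1}=O(\lambda^{-k-1})$, while $\|\tilde v_j\|_{H^1}=O(\lambda^{1/2})$.

Insert these expansions and (7) in (6), and integrate in $s$. Identifying $\xi$ with the tangent vector $\nabla(x'\cdot\xi)$, we get
$$
0=k!\,\lambda^{1-k}\int_\Gamma\frac{\chi^2\,c\;\Theta_0\xi\cdot\xi}{(\mu_1+\overline{\mu_2})^{k+1}}\,dS+O(\lambda^{-k}).
$$
So the integral vanishes for every $\chi$. Concentrating $\chi^2$ at a point gives $c=0$. ∎

Put $\mathcal D=\operatorname{supp}(K_1-K_2)\subset\overline\Omega$. The next lemma is a nonlinear version of the standard domain extension argument.

**Lemma 5.** *Assume (F) and (H), and let $\Gamma_0\subset\Gamma$ be compact. There are a smooth domain $\tilde\Omega\supset\Omega\cup\Gamma_0$, an open set $\tilde\Gamma\subset\partial\tilde\Omega$, and extensions of $K_j,u_j$ for which (H) holds. The set $\mathcal D$ is unchanged, and $\partial\tilde\Omega\setminus\tilde\Gamma=\partial\Omega\setminus\Gamma$. If $\Gamma$ meets every boundary component, so does $\tilde\Gamma$.*

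*Proof.* Extend $u_1$ smoothly beyond $\overline\Omega$. Take a small $b\in C_c^\infty(\Gamma)$ with $b\ge0$ and $b>0$ on $\Gamma_0$. Move each $x\in\partial\Omega$ to $x+b(x)\nu(x)$. This defines $\tilde\Omega$, and we let $\tilde\Gamma$ be the image of $\Gamma$. For small $b$, the function $u_1$ remains admissible.

Put $u_2=u_1$ on the added region, and put $K_j=\mathcal K[u_j]$. These functions are smooth by Lemma 4, and $K_1=K_2$ on $\Gamma$.

Perturb the new boundary value by a small element of $C_c^\infty(\tilde\Gamma)$, and let $U$ be the solution for $K_1$ on $\tilde\Omega$. Its trace on $\partial\Omega$ is $\varphi_0+h$, with $h\in C_c^\infty(\Gamma)$ small. Replace $U$ inside $\Omega$ by $S_2(0,h)$.

By (H), the gradients of $U$ and $S_2(0,h)$ agree on $\Gamma$. Their Hessians there differ by a multiple of $\nu\otimes\nu$, are positive definite, and have the same determinant. Hence the Hessians agree too.

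The glued function is therefore an admissible $C^2$ solution for $K_2$ on $\tilde\Omega$, and by (P1) it is the unique one with its boundary value. It has the same boundary value as $U$, and the same gradient on $\tilde\Gamma$. ∎

## 4. From boundary data to interior sources

Let $\beta:\overline\Omega\to\mathbb R$ be continuous. Put $E_a=\{x\in\overline\Omega:\beta(x)\le a\}$ and $E=E_0$.

**Lemma 6.** *Assume (F), (H) and $\mathcal D\subset E$. Suppose that, for all small $a\ge0$, every component of $\Omega\setminus E_a$ has a boundary point in $\Gamma\setminus E_a$. Let $Y_0\subset Y$ be the space of smooth pairs $(f,h)$ vanishing near $E$. Then, for all $(f,h)\in Y_0$ of sufficiently small norm in $Y$,*
$$
S_1(f,h)=S_2(f,h)\quad\text{on }\overline\Omega\setminus E. \tag{8}
$$

*Proof.* By (H) and (P2), identity (8) holds when $f=0$ and $h\in C_c^\infty(\Gamma)$ is small.

*Step 1: a dense subspace.* We claim that
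$$
Y_1=\big\{(L_1g,\;h+g|_{\partial\Omega}):\ h\in C_c^\infty(\Gamma\setminus E),\ g\in C^\infty(\overline\Omega),\ g=0\text{ near }E\big\}
$$
is dense in $Y_0$. This is the Runge argument of Lax and Malgrange.

Let $(f,h_0)\in Y_0$, and take a small $a>0$ such that this pair vanishes on $E_a$. Solve $L_1v=f$ with $v|_{\partial\Omega}=h_0$.

Suppose that $\psi\in L^2(\Omega)$ vanishes outside $E_a$ and is orthogonal to $v_{1,h}$ for all $h\in C_c^\infty(\Gamma\setminus E_a)$. Solve $L_1\zeta=\psi$ with $\zeta\in H^2\cap H_0^1$. By Green's formula, $\zeta$ has zero Cauchy data on $\Gamma\setminus E_a$. By unique continuation, $\zeta=0$ in $\Omega\setminus E_a$. Therefore
$$
\int_\Omega\psi v=\int_\Omega\zeta f+\int_{\partial\Omega}h_0\,\Sigma_1\nabla\zeta\cdot\nu=0.
$$
It follows that there are $h_i\in C_c^\infty(\Gamma\setminus E_a)$ with $v_i:=v_{1,h_i}\to v$ in $L^2(E_a)$.

On $\{\beta<a\}$, the function $v-v_i$ solves the homogeneous equation and vanishes on $\partial\Omega$. Take $\chi\in C^\infty(\overline\Omega)$ supported in $\{\beta<a\}$, with $\chi=1$ near $E$. Interior and boundary estimates give $\chi(v-v_i)\to0$ in $C^{2,\alpha}(\overline\Omega)$.

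With $g_i=(1-\chi)(v-v_i)$, we get $v_i+g_i\to v$ in $C^{2,\alpha}$. Applying $L_1$ and taking traces proves the claim.

*Step 2: induction on the Taylor series.* Define
$$
\Phi=(S_1-S_2)|_{\Omega\setminus E},
$$
with values in $L^\infty(\Omega\setminus E)$. By (P3), on a ball about $0$ in $Y$ we have $\Phi=\sum_k\Phi_k$, where $\Phi_k$ is a continuous homogeneous polynomial of degree $k$. We know that $\Phi_0=0$. Suppose that $\Phi_0,\dots,\Phi_{k-1}$ vanish on $Y_0$.

Take $h,g$ as in the definition of $Y_1$. For small $s$, put $a_j(s)=S_j(0,sh)+sg$. Outside $E$ we have $a_1(s)=a_2(s)$ and $K_1=K_2$. Near $E$ we have $\mathcal K[a_j(s)]=K_j$. Hence
$$
f_s:=\mathcal K[a_1(s)]-K_1=\mathcal K[a_2(s)]-K_2\quad\text{on }\overline\Omega,
$$
and $\gamma(s):=(f_s,\,s(h+g|_{\partial\Omega}))$ belongs to $Y_0$.

By uniqueness, $a_j(s)=S_j(\gamma(s))$, so $\Phi(\gamma(s))=0$. Also
$$
\gamma(s)=s\,(L_1g,\;h+g|_{\partial\Omega})+O(s^2).
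$$
Since $\gamma(s)\in Y_0$, the terms $\Phi_l(\gamma(s))$ with $l<k$ vanish identically. Dividing by $s^k$ and letting $s\to0$ shows that $\Phi_k=0$ on $Y_1$. By density, $\Phi_k=0$ on $Y_0$. Summing the series proves (8). ∎

## 5. Thin tubes and line integrals

**Proposition 7.** *Let $n\ge3$, and assume (F) and (H). Suppose that a closed ball $\overline B$ contains $\mathcal D\cup(\partial\Omega\setminus\Gamma)$. Then $K_1=K_2$ near every point $x_0\in\Omega\cap\partial B$.*

*Proof.* Let $B$ have centre $x_c$ and radius $R$. Lemma 6 applies with $\beta=|x-x_c|-R$: from any point of $\Omega\setminus E_a$, the outward radial ray first meets $\partial\Omega$ in $\Gamma\setminus E_a$. So (8) holds with $E=\overline\Omega\cap\overline B$. In particular, $u_1=u_2$ outside $E$.

### Step 1. Rescaling and a cavity

After a rigid motion, $x_0=0$ and $x_c=-Re_n$. The functions $u_1,u_2$ have the same value and the same gradient $p_0$ at $0$. For small $\delta>0$ and $y=(y',y_n)$, put
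$$
Ay=\Big(\delta y',\frac{\delta^2y_n}{2R}\Big),\qquad \hat u(y)=\delta^{-2}\big(u(Ay)-u_1(0)-p_0\cdot Ay\big).
$$
This transforms (1) into an equation of the same form, with
$$
\hat K_j(y)=\frac{\delta^2}{4R^2}K_j(Ay),\qquad \hat F(q)=F\big(p_0+(\delta q',2Rq_n)\big).
$$
Condition (F) and conclusion (8) are preserved. We work in the new variables and drop the hats. For all small $\delta$,
$$
\{|y|\le10\}\subset\Omega,\qquad E\subset\{y_n\le-|y'|^2\},\qquad |u_j|\le C_0\ \text{ on }\{|y|\le10\},
$$
where $C_0$ is independent of $\delta$.

For $(z,t)\in\mathbb R^{n-1}\times\mathbb R$ and $r=|z|$, define
$$
P_0(z,t)=r+r^{n/2}(1+t^2/30).
$$
Let $C_1=C_1(n)\ge2$ bound $P_0$ and $|\nabla P_0|$ on $\{0<r\le5,\ t^2\le3\}$, and put $M=2(C_0+C_1+2)$.

The rescaled $K_j$ are $O(\delta^2)$, and the rescaled $F$ is locally bounded uniformly in $\delta$. So we can fix $\delta$, once and for all, such that
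$$
K_j(y)F(q)\le\tfrac1{50}\qquad\text{for }|y|\le10,\ |q|\le M+C_1,\ j=1,2. \tag{9}
$$

Choose a smooth convex domain $O_0$ with
$$
\{|y'|<2,\ 1<y_n<2\}\subset O_0\subset\{|y'|<3,\ 1<y_n<2\},
$$
and let $O=\{y:(y',y_n+|y'|^2)\in O_0\}$. Then $\overline O\subset\{|y|<10\}\setminus E$, and $\Omega'=\Omega\setminus\overline O$ is a smooth connected domain. The cap
$$
Z=\{-2<y_n\le1-|y'|^2\}
$$
is relatively open in $\overline{\Omega'}$. Its curved top lies in $\partial O$, and its relative boundary lies in $\{y_n=-2\}$.

Fix a line that meets $E$ and lies in a hyperplane $\{y_n=c\}$, with $-1<c\le0$. Write it as $y^0+\mathbb Re$, where $|e|=1$, $e\perp e_n$ and $y^0\perp e$. Use the orthonormal coordinates
$$
y=y^0+z+te,\qquad z\in e^\perp,\qquad r=|z|.
$$
Since $|(y^0)'|^2\le-c<1$, we have $t^2\le3$ and $r\le5$ on $\overline Z$. For small $z$, the line $y^0+z+\mathbb Re$ meets $Z$ in the segment $|t|\le T(z)$, where
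$$
T(z)^2=1-(y^0+z)_n-|(y^0+z)'|^2\in(\tfrac12,2).
$$
Both endpoints of this segment lie on $\partial O$. We shall prove that
$$
\int_{-T(0)}^{T(0)}(K_1-K_2)(y^0+te)\,dt=0. \tag{10}
$$

### Step 2. Two local subsolutions

Put $m=n/2\ge3/2$ and $g(t)=1+t^2/30$. For $r>0$, the Hessian of $P_0$ has $n-2$ angular eigenvalues equal to $\partial_rP_0/r\ge1/r$. Its remaining block is
$$
\begin{pmatrix}m(m-1)r^{m-2}g&mr^{m-1}g'\\ mr^{m-1}g'&r^mg''\end{pmatrix}.
$$
This block has positive diagonal. For $t^2\le3$, its determinant is
$$
mr^{n-2}\big((m-1)gg''-m(g')^2\big)\ge mr^{n-2}\Big(\frac{m-1}{15}-\frac m{75}\Big)\ge\frac{r^{n-2}}{50}.
$$
Thus $D^2P_0>0$ and $\det D^2P_0\ge1/50$ there. Set
$$
\ell(y)=M(y_n+\tfrac32),\qquad P=\ell+P_0.
$$
Note that $\ell$ does not depend on $t$. By (9), $P$ is a subsolution for both $K_1$ and $K_2$ on $\overline Z\setminus\{r=0\}$. By the choice of $M$,
$$
P\le u_j-2\ \text{ on }\overline Z\cap\{y_n=-2\},\qquad P\ge u_j+2\ \text{ on }Z\cap\{y_n\ge-1\}. \tag{11}
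$$

Next let $\sigma>0$ be small. Given a smooth function $w(z,t)$ and a constant $\kappa$, both independent of $\sigma$, define on $Z\cap\{r\le\sigma\}$
$$
Q^0=\ell+\frac\sigma4+\frac{r^2}{2\sigma},\qquad Q[w,\kappa]=Q^0+\sigma^{n-1}\Big(w+\kappa\frac{r^2}{\sigma^2}\Big).
$$
The matrix $A_\sigma=\operatorname{diag}(\sigma^{1/2}I_{n-1},\sigma^{-(n-1)/2})$ has determinant one, and
$$
A_\sigma\,D^2Q[w,\kappa]\,A_\sigma=
\begin{pmatrix}(1+2\kappa\sigma^{n-2})I+O(\sigma^n)&O(\sigma^{n/2})\\O(\sigma^{n/2})&w_{tt}\end{pmatrix}.
$$
Since $n\ge3$, it follows that
$$
\det D^2Q[w,\kappa]=w_{tt}+O(\sigma),\qquad \nabla Q[w,\kappa]=Me_n+z/\sigma+O(\sigma). \tag{12}
$$
If $w_{tt}$ has a positive lower bound, then $Q[w,\kappa]$ is admissible for small $\sigma$.

Take $w_0=\frac12(t^2-T(z)^2)$, so that $-1\le w_0\le0$ in the tube. By (9) and (12), the function $Q=Q[w_0,0]$ is a subsolution for both curvatures on $Z\cap\{r\le\sigma\}$ when $\sigma$ is small.

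### Step 3. Gluing

On $Z\cap\{r\le\sigma\}$,
$$
Q-P=\sigma\Big(\frac14-\frac r\sigma+\frac{r^2}{2\sigma^2}\Big)+O(\sigma^{3/2}).
$$
For small $\sigma$, this is greater than $\sigma/10$ when $r\le\sigma/8$, and less than $-\sigma/10$ when $\sigma/2\le r\le\sigma$.

Define $P_\sigma=\max_{\sigma/10}(P,Q)$ for $r\le\sigma$, and $P_\sigma=P$ elsewhere in $\overline Z$. Near the singular axis of $P$, this function equals $Q$. So by (P4) it is a smooth subsolution for both curvatures on $\overline Z$, and $P_\sigma\ge P$. Now put
$$
\underline u_j=\max\nolimits_1(u_j,P_\sigma)\ \text{ on }Z,\qquad \underline u_j=u_j\ \text{ on }\overline{\Omega'}\setminus Z.
$$
For small $\sigma$, the tube $\{r\le\sigma\}$ lies in $\{y_n>-1\}$. Hence (11) shows that $\underline u_j$ is a smooth subsolution for $K_j$ on $\overline{\Omega'}$, and that
$$
\underline u_j=Q\quad\text{on }Z\cap\{r\le\sigma/8\}. \tag{13}
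$$
Since $u_1=u_2$ on $\partial\Omega'=\partial\Omega\cup\partial O$, also $\underline u_1=\underline u_2$ on $\partial\Omega'$.

### Step 4. Analytic continuation

Fix $\sigma$. For $0\le s\le1$, the function $(1-s)u_j+s\underline u_j$ is a subsolution for $K_j$ on $\overline{\Omega'}$. Its trace is independent of $j$, and on $\partial\Omega$ it is independent of $s$.

Guan's theorem gives a smooth admissible solution $U_j^s$ on $\overline{\Omega'}$ with this trace. By (P3) on $\Omega'$, the map $s\mapsto U_j^s\in C^{2,\alpha}(\overline{\Omega'})$ is real analytic on $[0,1]$, and $U_j^0=u_j$.

For small $s$, extend $U_1^s-u_1$ into $O$ by Seeley's extension operator, which preserves smoothness and is bounded in $C^{2,\alpha}$. The resulting extension of $U_1^s$ equals $S_1(f_s,0)$ for a small smooth source $f_s$ supported in $\overline O$.

By (8), $S_2(f_s,0)$ agrees with this extension outside $E$, and in particular on $\partial O$. By (P1), the restriction of $S_2(f_s,0)$ to $\Omega'$ is therefore $U_2^s$.

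Thus $U_1^s=U_2^s$ outside $E$ for small $s$, and by analyticity for all $s\in[0,1]$. Writing $U_j=U_j^1$, we have for every small $\sigma$
$$
U_1=U_2\quad\text{on }\overline{\Omega'}\setminus E. \tag{14}
$$

### Step 5. The limit on the axis

On $Z\cap\{r\le\sigma/8\}$, put
$$
W_j^\sigma=\sigma^{1-n}(U_j-Q^0).
$$
By (13), $W_j^\sigma=0$ at $t=\pm T(z)$. Since $W_j^\sigma$ is convex in $t$, it is nonpositive. By (P1), $U_j\ge\underline u_j$, so $W_j^\sigma\ge w_0$. Hence
$$
-1\le W_j^\sigma\le0. \tag{15}
$$

Let $F_0=F(Me_n)$. For small $z$, define the smooth function $w_j$ by
$$
\partial_t^2w_j(z,t)=F_0K_j(y^0+z+te),\qquad w_j(z,\pm T(z))=0. \tag{16}
$$
By (9), $0<\partial_t^2w_j\le1$. Therefore $-1\le w_0\le w_j\le0$ for $|t|\le T(z)$.

Given $\varepsilon\in(0,1)$, choose $\rho\in(0,1/8)$ such that
$$
|F(Me_n+q)/F_0-1|\le\varepsilon/2\qquad\text{for }|q|\le2\rho.
$$
On the closure of $G=\{r<\rho\sigma,\ |t|<T(z)\}\subset\Omega'$, consider the barriers
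$$
Q_-=Q[(1+\varepsilon)w_j,\,-\rho^{-2}],\qquad Q_+=Q[(1-\varepsilon)w_j,\,\rho^{-2}].
$$
For small $\sigma$ they are admissible, and (12) gives
$$
\mathcal K[Q_-]\ge\frac{1+\varepsilon}{1+\varepsilon/2}K_j-O(\sigma)>K_j,\qquad
\mathcal K[Q_+]\le\frac{1-\varepsilon}{1-\varepsilon/2}K_j+O(\sigma)<K_j.
$$

We check that $Q_-\le U_j\le Q_+$ on $\partial G$. On the ends $t=\pm T(z)$, this holds because $w_j=W_j^\sigma=0$. On the side $r=\rho\sigma$, it follows from (15), since
$$
(1+\varepsilon)w_j-1\le-1\qquad\text{and}\qquad(1-\varepsilon)w_j+1\ge0.
$$
By (P1), $Q_-\le U_j\le Q_+$ in $G$. On the axis this says
$$
(1+\varepsilon)w_j(0,t)\le W_j^\sigma(0,t)\le(1-\varepsilon)w_j(0,t)
$$
for all small $\sigma$. Since $\varepsilon$ was arbitrary, $W_j^\sigma(0,\cdot)\to w_j(0,\cdot)$ uniformly as $\sigma\to0$.

### Step 6. Inversion

Points of the axis with $T(0)^2-1<t^2\le T(0)^2$ lie outside $E$. By (14) and Step 5, $w_1(0,t)=w_2(0,t)$ on these two intervals. So the $t$-derivatives agree at both endpoints, and integrating (16) proves (10).

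Fix $c\in(-1,0]$. The function $(K_1-K_2)(\cdot,c)$, extended by zero, is smooth and compactly supported in $\mathbb R^{n-1}$. Its integral vanishes on lines meeting $E$ by (10), and trivially on all other lines. Since $n-1\ge2$, every frequency is orthogonal to some line direction. So the Fourier transform of this function vanishes.

Therefore $K_1=K_2$ in $\Omega\cap\{y_n>-1\}$, which is a neighbourhood of $x_0$. ∎

## 6. Proof of Theorem 1

**(b)** Let $C=\operatorname{conv}(\partial\Omega\setminus\Gamma)$. This is a compact convex set, possibly empty. Suppose that there is a point $x_1\in\mathcal D\setminus C$.

Choose $x_c\ne x_1$ such that $|x-x_c|<|x_1-x_c|$ for all $x\in C$. When $C\neq\emptyset$, such a point is found by separating $x_1$ from $C$ by a hyperplane and moving far along its normal, on the side of $C$.

Let $x_0$ maximize $|x-x_c|$ over $\mathcal D$, and let $B$ be the ball with centre $x_c$ and $x_0\in\partial B$. Then $\mathcal D\cup C\subset\overline B$ and $x_0\notin C$, so $x_0\in\Omega\cup\Gamma$. By Lemma 5, we may assume that $x_0\in\Omega$. Proposition 7 then gives $x_0\notin\mathcal D$, a contradiction.

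**(a)** This is the case $C=\emptyset$ of (b).

**(c)** We reduce to full data, as Ammari and Uhlmann [AU] did for the Schrödinger equation. The set $\mathcal D\cap\partial\Omega$ is a compact subset of $\Gamma$. By Lemma 5, we may assume that $\mathcal D\subset\Omega$.

Apply Lemma 6 with $\beta=\varepsilon-\operatorname{dist}(\cdot,\partial\Omega)$, for small $\varepsilon>0$. Its hypothesis holds because the components of $\Omega\setminus E_a$ are collars of the boundary components, each of which meets $\Gamma$. We get $S_1(0,h)=S_2(0,h)$ near $\partial\Omega$ for every small $h\in C^\infty(\partial\Omega)$. So (H) holds with $\Gamma=\partial\Omega$, and (a) applies. ∎

## 7. Gauge rigidity and the planar theorem

**Proof of Theorem 3.** Put
$$
N=DJ,\qquad p=(\nabla u_2)\circ J,\qquad V=p-\nabla u_1,\qquad X=J-\mathrm{id}.
$$
The unknown $V$ was introduced in [L], where two-dimensional cofactor identities give a closed system for it. In general dimension we couple it to $X$. For $F=1$ and full data, compare the gauge argument in [UZ1].

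*Cauchy data.* A change of variables in (2) gives
$$
L_1(f\circ J)=|\det N|\,(L_2f)\circ J. \tag{17}
$$
Since $J$ fixes $\Gamma$ and preserves $\partial\Omega\setminus\Gamma$, we have $v_{1,h}=v_{2,h}\circ J$ for $h\in C_c^\infty(\Gamma)$. By (5), $N^T\nabla v_{2,h}=\nabla v_{2,h}$ on $\Gamma$.

At each $x\in\Gamma$, the vectors $\nabla v_{2,h}(x)$ span $\mathbb R^n$. Indeed, their tangential parts are arbitrary. Moreover, a nonzero $h\ge0$ vanishing near $x$ gives a nonzero normal vector, by Hopf's lemma. Hence $N=I$ on $\Gamma$, and so
$$
X=0,\qquad DX=0,\qquad V=0\qquad\text{on }\Gamma. \tag{18}
$$
By connectedness, $d:=\det N>0$ on $\overline\Omega$.

*A closed system.* Write $H_j=D^2u_j$, so that $\Sigma_j=K_jH_j^{-1}$. Put $\varrho=d\,(K_2\circ J)/K_1$. Inverting (2) gives
$$
H_2\circ J=\varrho\,N^{-T}H_1N^{-1}.
$$
Taking determinants and using $\det H_j=K_jF(\nabla u_j)$, we find
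$$
\varrho^{\,n-1}=\det(I+DX)\,\frac{F(\nabla u_1+V)}{F(\nabla u_1)}.
$$
Thus $|\varrho-1|\le C(|DX|+|V|)$. Here and below, constants may depend on $u_1$, $u_2$ and $J$.

Since $Dp=(H_2\circ J)N$, we have
$$
DV=(\varrho N^{-T}-I)H_1.
$$
Let $b=-\nabla\log F$. Applying (17) and (3) to the coordinate functions gives, componentwise,
$$
L_1X=K_1\big(\varrho\,b(\nabla u_1+V)-b(\nabla u_1)\big).
$$
Consequently
$$
|L_1X|+|DV|\le C(|DX|+|V|)\quad\text{in }\Omega. \tag{19}
$$

*Unique continuation.* Let $\Omega^+$ be the union of $\Omega$ and a small ball centred on $\Gamma$. Extend $L_1$ smoothly and elliptically to $\Omega^+$, and extend $X,V$ by zero. By (18), $X\in H^2_{\rm loc}$ and $V\in H^1_{\rm loc}$, and (19) holds almost everywhere.

Suppose that $\mathcal Z=\operatorname{supp}(X,V)$ is nonempty. It is a proper closed subset of the connected set $\Omega^+$. So some closed ball in $\Omega^+$ meets $\mathcal Z$ in exactly one point $x_*$, lying on the boundary of the ball. Let $x_c$ be its centre.

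Put $\omega=\exp(-\lambda|x-x_c|^2)$, with $\lambda$ large and fixed. For $w$ supported in a small ball $B_*$ about $x_*$ and for large $\tau$, we have the $L^2$ estimates
$$
\tau^3\|e^{\tau\omega}w\|^2+\tau\|e^{\tau\omega}\nabla w\|^2\le C\|e^{\tau\omega}L_1w\|^2,\qquad
\tau^2\|e^{\tau\omega}w\|^2\le C\|e^{\tau\omega}\nabla w\|^2.
$$
The first, for $w\in H^2$, is the classical elliptic Carleman estimate [H, Chapter VIII]. The second, for $w\in H^1$, follows by integrating $\operatorname{div}(e^{2\tau\omega}w^2\nabla\omega)$, since $\nabla\omega\ne0$ on $\overline{B_*}$.

Take $\chi\in C_c^\infty(B_*)$ equal to $1$ near $x_*$. On $\mathcal Z\cap\operatorname{supp}\nabla\chi$, we have $\omega\le\omega_0$ for some $\omega_0<\omega(x_*)$. Apply the first estimate to $\chi X$ and the second to $\chi V$, and add. Using (19) and absorbing terms for large $\tau$, we obtain
$$
\|e^{\tau\omega}\chi X\|^2+\|e^{\tau\omega}\chi V\|^2\le Ce^{2\tau\omega_0}.
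$$
Letting $\tau\to\infty$ shows that $X=V=0$ near $x_*$, a contradiction.

Thus $J=\mathrm{id}$ and $\nabla u_1=\nabla u_2$. Equation (1) gives $K_1=K_2$. ∎

**Proof of Theorem 2.** We use the following result of Imanuvilov, Uhlmann and Yamamoto [IUY, Theorem 1.2].

*Let $\Omega\subset\mathbb R^2$ be a smooth bounded domain, possibly multiply connected, and let $\Gamma\subset\partial\Omega$ be nonempty and open. Let $\Sigma_1,\Sigma_2\in C^{7+\alpha}(\overline\Omega)$ be symmetric and positive definite. Suppose that the equations $\operatorname{div}(\Sigma_j\nabla v)=0$ have the same conormal data on $\Gamma$ for all Dirichlet data supported in $\Gamma$. Then (2) holds for a $C^{8+\alpha}$ diffeomorphism $J$ of $\overline\Omega$ fixing $\Gamma$ pointwise.*

By (5), the hypothesis holds for smooth Dirichlet data, and by density it holds for $H^{1/2}$ data. Theorem 3 now gives $K_1=K_2$. ∎

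**Remark (conditional on [O]).** The main theorem of the preprint [O] concerns two smooth metrics on a compact connected manifold of dimension $n\ge3$. It states that if their Dirichlet energy forms agree for data supported in a nonempty proper open boundary patch, then they are isometric by a smooth diffeomorphism fixing that patch.

Assume (H₁), and shrink $\Gamma$ if necessary. By (5), this statement applies to $g_j=(\det\Sigma_j)^{1/(n-2)}\Sigma_j^{-1}$ and yields (2). Granting [O], Theorem 3 therefore extends Theorem 2 to every dimension.
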